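# VERTEX-REINFORCED RANDOM WALK EVENTUALLY GETS STUCK ON EVERY GRAPH OF BOUNDED DEGREE

Claude

*Autonomous unpublished manuscript*

A vertex-reinforced random walk (VRRW) moves to a neighbor of its current position with probability proportional to one plus the number of earlier visits to that neighbor. Volkov showed that on a graph of bounded degree its range is finite with positive probability. He conjectured that the range is finite with probability 1, and proved this for trees. We prove the conjecture for all graphs of bounded degree. We also show that the number of vertices visited infinitely often is almost surely bounded by a constant that depends only on the maximal degree.

## 1. General introduction.

Let $G$ be a connected graph without loops or multiple edges, with vertex set $V$, $|V|\ge2$, and with all degrees at most $\Delta$. Write $x\sim v$ when $x$ and $v$ are neighbors. Fix $v_0\in V$, $\alpha\ge1$ and initial weights $a_v\in[\alpha^{-1},\alpha]$. The VRRW started from $v_0$ is the process $(X_n)_{n\in\mathbb N}$ defined by $X_0=v_0$ and

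$$\mathbb P(X_{n+1}=x\mid X_0,\dots,X_n)=\mathbb 1_{\{x\sim X_n\}}\frac{Z_n(x)}{\sum_{v\sim X_n}Z_n(v)},\qquad Z_n(v):=a_v+\sum_{i=0}^n\mathbb 1_{\{X_i=v\}}.$$

We call it *standard* when $a_v=1$ for all $v$. Let $R$ be the set of visited vertices and $R'$ the set of vertices visited infinitely often.

The model is due to Pemantle [8]; see [9] for a survey. On the integers, its behavior was determined by Pemantle and Volkov [10] and Tarrès [15].

THEOREM 1.1 ([10, 15]). *For the standard VRRW on $\mathbb Z$, almost surely $|R|<\infty$ and $|R'|=5$.*

Volkov [16] considered general graphs. The first part of his result was later extended by Benaïm and Tarrès [3].

THEOREM 1.2 ([16]). *For the standard VRRW on a connected graph of bounded degree, $\mathbb P(|R|<\infty)>0$. If the graph is a tree, then $\mathbb P(|R|<\infty)=1$.*

CONJECTURE 1 (Volkov [16]). *One has $\mathbb P(|R|<\infty)=1$ on every graph of bounded degree.*

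Almost sure localization on such graphs is known when $Z_n(v)$ is replaced by a reciprocally summable function of $Z_n(v)$ [2, 4]. For linear reinforcement, we know of no published proof beyond trees; a recent account of the literature is given in [11]. Our result is the following.

THEOREM 1.3. *For every $\Delta$ there is a constant $N(\Delta)$ such that, for all $G$, $v_0$ and $(a_v)$ as above,*

$$\mathbb P\big(|R|<\infty\ \text{ and }\ |R'|\le N(\Delta)\big)=1.$$

Nothing is assumed about the cycles, cliques or growth of $G$. The theorem covers the triangular lattice and all Cayley graphs of finitely generated groups. It also covers arbitrarily large initial weights, that is, arbitrarily weak linear reinforcement. Some condition on the degrees is needed: on a tree whose vertices of generation $k$ have $(k+1)^2$ children, the walk has a positive probability of never stepping back. We do not optimize $N(\Delta)$ or determine the shape of $R'$.

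The only earlier result on VRRWs that we use without proof is the first part of Theorem 1.2. Several tools are adapted from other work. The continuous-time representation in Lemma 2.1 is that of Qin and Tarrès [12], and is analogous to a construction in [13]. The change of measure in Section 3.4 adapts a martingale of Sabot and Tarrès [14] to growing conductances. The Lyapunov function in Section 5.2 is a version of the one in [1, 3, 8], written in similarity variables as in [5]. Monotone quadratic forms are a classical way to bound Lyapunov exponents [17], and the integrality argument at the end of Section 4 is familiar from [7].

## 2. Introduction to the ideas of the proof.

### 2.1. Notation.

Let $A$ be the adjacency operator, $(Au)_x=\sum_{v\sim x}u_v$, and let $\mathbb B(x,r)$ be the ball of radius $r$ around $x$ for the graph distance. For $B\subset V$, let $\bar B$ be the set of vertices within distance 1 of $B$. Vectors of $\mathbb R^B$ are extended by zero. Products and real functions of vectors are taken coordinatewise. We write $\|\cdot\|_p$ for the $\ell^p$ norm and Leb for Lebesgue measure.

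The letters $C$ and $c$ denote positive constants that depend only on $\Delta$ and may change from line to line. Constants that also depend on $\alpha$ are written $\mathrm{Cst}(\Delta,\alpha)$. "For large $T$" means for all $T$ beyond an a.s. finite random threshold, and the constant in $O(\cdot)$ may be random. We fix $\kappa:=6400$.

### 2.2. Sketch of the proof.

The usual comparison of a VRRW with a differential equation requires the walk to reach equilibrium before its weights change appreciably. This fails when heavily visited regions are separated by seldom visited vertices (see [15], Section 2.2). We obtain a comparison that does not require equilibrium, by giving each vertex its own clock.

We work in continuous time. Given $W\in(0,\infty)^V$, let $P_W$ be the law of the process $(Y_t)$ that starts from $v_0$ and jumps to each neighbor $x$ of its position at rate $\zeta_x(t)$, where

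$$\ell_x(t):=\int_0^t\mathbb 1_{\{Y_u=x\}}\,du,\qquad h(t):=A\ell(t),\qquad \zeta(t):=We^{h(t)},\qquad N(t):=A\zeta(t).$$

Note that $\zeta_x$ is constant while $Y$ stays at $x$. Under $\mathbb P$, we first choose the $W_x$ independently, with Gamma laws of shape $Z_0(x)$ and scale 1, and then run $Y$ under $P_W$. Let $\hat Z_x(t)$ be $a_x$ plus the number of visits of $Y$ to $x$ up to time $t$.

LEMMA 2.1. *Under $\mathbb P$, in its own filtration, $Y$ jumps to each neighbor $x$ at rate $\hat Z_x(t)$. It does not explode, and its jump chain is the VRRW.*

PROOF. Under $P_W$, a trajectory on $[0,t]$ that jumps to $x_1,\dots,x_j$ at times $t_1<\dots<t_j$ has density

$$\prod_{i=1}^j\zeta_{x_i}(t_i)\,\exp\Big(-\int_0^tN_{Y_u}(u)\,du\Big).\tag{1}$$

The integral equals $\sum_xW_x(e^{h_x(t)}-1)$. Hence, given the trajectory, $\zeta_x(t)$ has the Gamma law of shape $\hat Z_x(t)$, whose mean is $\hat Z_x(t)$. After $j$ jumps the total rate is at most $\alpha\Delta+j+1$, which excludes explosion. $\square$

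Let $B_T$ be the set of vertices visited by $Y$ up to time $T$, and let $n_T:=|B_T|$. Our first tool is a time reversal. It shows that the vector of local times, slightly randomized, has a density controlled by the weight of the *currently occupied* vertex alone.

LEMMA 2.2. *Let $B\ni v_0$ be finite, let $\mathcal X\subset\mathbb R^B$ be a Borel set and let $M,T>0$. For every $W$,*

$$\int_{[0,1]^B}P_{We^{A\lambda}}\big(B_T\subset B,\ \lambda+\ell(T)\in\mathcal X,\ \zeta_{Y_T}(T)\le M\big)\,d\lambda\le\frac{|B|\,M}{W_{v_0}}\,\mathrm{Leb}(\mathcal X).$$

PROOF. For $x\in B$ and $\lambda'\in\mathbb R^B$, consider the process started from $x$ whose jump rates are given by the weights $W\exp(A(\lambda'-\check\ell(t)))$, where $\check\ell$ is its own local time. Take a trajectory in the event above, and put $x=Y_T$ and $\lambda'=\lambda+\ell(T)$. Along the reversed trajectory, this process sees the same weights as $Y$, in reverse order.

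Let $\zeta^{(0)},\dots,\zeta^{(j)}$ be the weights of the occupied vertex during the successive stays of $Y$. The forward and reversed densities have the same exponential factor, multiplied by $\zeta^{(1)}\cdots\zeta^{(j)}$ and by $\zeta^{(0)}\cdots\zeta^{(j-1)}$, respectively. Their ratio is $\zeta^{(j)}/\zeta^{(0)}\le M/W_{v_0}$. For a fixed trajectory, $\lambda\mapsto\lambda'$ is a translation. For fixed $(x,\lambda')$, the reversed densities have total mass at most 1. Fubini's theorem gives the result. $\square$

We measure the heights of all the visited vertices together by

$$H_T:=\sup_{k>0}\,k\,\big|\{x\in B_T:\ln\zeta_x(T)\ge k\}\big|,\qquad\omega_T:=H_T/n_T.$$

A walk that enters a new region from a vertex of small weight has a fair chance of being trapped there. This forces the heights to be large.

LEMMA 2.3. *Almost surely $\omega_T\to\infty$ and, for large $T$,*

$$\omega_T\ge c\ln(2+n_T),\qquad T\le n_T\omega_T^3,\qquad T^{2/3}\le H_T\le2\Delta T.$$

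We now define the clocks. Given a horizon $\Theta\in(0,\infty]$, let

$$U_x^\Theta(t):=\int_t^\Theta\frac{d\ell_x}{\zeta_x},\qquad y_x^\Theta(\tau):=\int_0^\Theta\mathbb 1_{\{U^\Theta_x(t)>e^{-\tau}\}}\,d\ell_x(t).$$

Corollary 3.1 shows that $U^\infty$ is finite. The clock $U_x^\Theta$ counts down to zero, and $y_x^\Theta(\tau)$ is the local time at $x$ when this clock reads $e^{-\tau}$. In particular $y^\Theta(\infty)=\ell(\Theta)$. With $\theta_x(s):=\inf\{t\ge0:U_x^\Theta(t)\le s\}$, a change of variables shows that $y_x^\Theta$ is absolutely continuous and that, a.e.,

$$\dot y_x^\Theta(\tau)=s\,\zeta_x(\theta_x(s))\,\mathbb 1_{\{s<U^\Theta_x(0)\}},\qquad s=e^{-\tau}.\tag{2}$$

If neighboring clocks agreed exactly, $y^\Theta$ would solve

$$\dot y=W\exp(Ay-\tau).\tag{3}$$

We measure their disagreement by

$$D^\Theta(T):=\int_0^T\sum_{v\sim Y_t}\zeta_v(t)\Big(\sqrt{U^\Theta_{Y_t}(t)}-\sqrt{U_v^\Theta(t)}\Big)^+dt.$$

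LEMMA 2.4. *Let $T\le\Theta$ be finite, and let $\tau_1\in(0,\infty]$ satisfy $U_x^\Theta(T)\le e^{-\tau_1}$ for all $x$. Then $y=y^\Theta$ satisfies*

$$\sum_{x\in\bar B_T}\int_0^{\tau_1}e^{\tau/2}\,\big|\dot y_x-W_xe^{(Ay)_x-\tau}\big|\,d\tau\le4D^\Theta(T)+2\sum_{x\in\bar B_T}W_x.$$

LEMMA 2.5. *There is a jointly measurable family of events $(\mathcal S_T)$ with $\mathbb P(\mathcal S_T)\le e^{-T}$ such that, almost surely, for large $T$, either $\mathcal S_T$ occurs or $D^T(T)\le T\ln^2T$.*

Thus $\ell(T)$ is the endpoint of an approximate solution of (3). The core of the paper is a deterministic estimate, Proposition 4.1. It shows that the possible endpoints occupy a volume of at most $e^{-cH_T}$. In view of Lemma 2.2, the weight of the occupied vertex must then be at least $e^{cH_T}$.

PROPOSITION 2.1. *There is $c_0>0$, depending only on $\Delta$, such that the set*

$$\mathcal T:=\{T\ge1:\ \ln\zeta_{Y_T}(T)<c_0H_T\ \text{ or }\ D^T(T)>T\ln^2T\}$$

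*satisfies $\int_{\mathcal T}e^{\sqrt T}\,dT<\infty$ almost surely.*

At any time, at most $1/c_0$ visited vertices have such a weight. It remains to prevent this small group of vertices from drifting to infinity, which we do with the Łojasiewicz inequality.

PROPOSITION 2.2. *Almost surely there is a set $S\subset V$ with $|S|\le C$ and $\sum_{x\notin S}\ell_x(\infty)<\infty$.*

PROOF OF THEOREM 1.3. By Lemma 2.1, $Y$ jumps to unvisited vertices at rate at most $\alpha\Delta$. Fix a finite set $S$. By Lemma A.1, a.s. on $\{\sum_{x\notin S}\ell_x(\infty)<\infty\}$, only finitely many such jumps start outside $S$. At most $\Delta|S|$ of them start in $S$. There are countably many finite sets $S$, so Proposition 2.2 gives $|R|<\infty$ a.s.

Now let $S$ be as in Proposition 2.2. If $x$ has no neighbor in $S$, then $\zeta_x$ is bounded, and $x\notin R'$ by Lemma 3.1. Hence $|R'|\le\Delta|S|$. $\square$

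### 2.3. Outline of contents.

Section 3 contains martingale estimates and the proofs of Lemmas 2.3–2.5. Section 4 proves the volume estimate and can be read on its own. Propositions 2.1 and 2.2 are proved in Sections 5.1 and 5.2. The Appendix collects the standard facts that we use.

## 3. Preliminary results.

### 3.1. Martingale results.

Here compensators refer to the filtration in which $W$ is known at time 0. Let $\Lambda_x(t):=\int_0^tN_x\,d\ell_x$.

LEMMA 3.1. *Almost surely there is $K<\infty$ such that $b_T:=K\ln(2+n_T)$ is at least $\alpha+1$ and has the following properties. For all $T,t\ge0$ and $x\in\bar B_T$:*

(i) $e^{-b_T}\le W_x\le b_T$;

(ii) *each of $\hat Z_x(t)$, $\zeta_x(t)$, $\Lambda_x(t)$ is at most $b_T$ plus four times either of the other two.*

PROOF. List the vertices $v_0,v_1,\dots$ in the order in which they enter $\bar B_t$, breaking ties by a fixed rule. The vertices of $\bar B_T$ have index at most $(\Delta+1)n_T$. For $i\ge1$, the event $\{v_i=x\}$ is independent of $W_x$, since $W_x$ plays no role before $Y$ reaches a neighbor of $x$. Therefore

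$$\mathbb P\big(v_i\text{ exists and }W_{v_i}\notin[i^{-2\alpha},4\ln i]\big)\le\mathrm{Cst}(\Delta,\alpha)\,i^{-2},$$

and (i) follows from the Borel–Cantelli lemma.

The numbers of arrivals at $v_i$ and of departures from $v_i$ differ by at most 1. Since $v_i$ is known before these counts start, their compensators are $\zeta_{v_i}-W_{v_i}$ and $\Lambda_{v_i}$. By Lemma A.1 and the Borel–Cantelli lemma, the suprema in Lemma A.1 are $O(\ln(2+i))$ for both counts. Together with (i), this gives (ii). $\square$

COROLLARY 3.1. *Almost surely $U_x^\infty(0)<\infty$ for all $x$. Moreover, for all $T$ and $x\in B_T$:*

(i) *if $\zeta_x(t)\ge18\Delta b_T$, then $U_x^\infty(t)\le\kappa/\zeta_x(t)$;*

(ii) *for every $\Theta$, $0\le\dot y_x^\Theta(\tau)\le\kappa$ for a.e. $\tau\ge\ln(\Delta b_T)$.*

PROOF. Every arrival at $x$ comes from a neighbor, so

$$\hat Z_x\le b_T+\sum_{v\sim x}\hat Z_v\le4N_x+(\Delta+1)b_T.$$

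Once $\zeta_x\ge18\Delta b_T$, Lemma 3.1 therefore gives $\zeta_x\le32N_x$ and $\zeta_x/8\le\Lambda_x\le5\zeta_x$. Hence

$$U_x^\infty(t)=\int_t^\infty\frac{d\Lambda_x}{N_x\zeta_x}\le800\int_t^\infty\frac{d\Lambda_x}{\Lambda_x^2}\le\frac{800}{\Lambda_x(t)}\le\frac{\kappa}{\zeta_x(t)}.$$

This proves (i), and (ii) follows from (2). If $\zeta_x$ is unbounded, then $U_x^\infty(0)<\infty$ by (i). Otherwise $\Lambda_x$, and hence $\ell_x$, is bounded, and the conclusion is the same. $\square$

LEMMA 3.2. *Almost surely, for large $T$, $\int_0^TN_{Y_t}(t)/\zeta_{Y_t}(t)\,dt\le T\ln^2T$.*

PROOF. The integral is the compensator of the sum of $1/\zeta_{Y_{t-}}(t)$ over the jump times $t\le T$. The weight of a vertex is the same at an arrival and at the next departure. So this sum is at most $1/W_{v_0}$ plus the sum of $1/\zeta_{Y_t}(t)$ over the same times. The compensator of the latter sum is at most $\Delta T$.

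Since $\mathbb E[1/W_{v_0}]=1/a_{v_0}\le\alpha$, the integral has mean at most $\alpha+\Delta T$. Apply Markov's inequality and the Borel–Cantelli lemma along $T=2^j$. $\square$

### 3.2. Proof of Lemma 2.3.

We first make Theorem 1.2 uniform. The connected rooted graphs with at least two vertices and degrees at most $\Delta$ form a compact space for the local topology. Consider the probability that the standard VRRW started from the root $o$ never leaves $\mathbb B(o,r)$. It depends only on the ball of radius $r+1$. The sets on which it is positive are therefore open. They increase with $r$ and, by Theorem 1.2, cover the space. Hence it is positive everywhere for some $r=r(\Delta)$, which we now fix.

Suppose instead that the weights $Z_0(v)$ on $\mathbb B(o,r+1)$ are arbitrary numbers $\beta_v\in[\alpha^{-1},\alpha+1]$. By the proof of Lemma 2.1, the same probability is the integral of a fixed function of $(W_v)_{v\in\mathbb B(o,r+1)}$ against the product of the Gamma laws of shapes $\beta_v$. These product laws are mutually absolutely continuous, and continuous in $\beta$ for total variation. There are finitely many possible balls, so the probability is at least $\mathrm{Cst}(\Delta,\alpha)>0$.

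Let $x\notin\mathbb B(v_0,r+1)$, and let $\sigma$ be the first time $X$ enters $\mathbb B(x,r+1)$. Put $M_x:=\max_{v\sim X_\sigma}Z_\sigma(v)$, with $M_x:=\infty$ if $\sigma=\infty$. After time $\sigma$, the walk follows a given geodesic to $x$ with conditional probability at least $\mathrm{Cst}(\Delta,\alpha)/M_x$. Indeed, all steps but the first involve only weights in $\mathbb B(x,r+1)$, and these stay in $[\alpha^{-1},\alpha+1]$. Consequently

$$\mathbb P\big(X\text{ eventually stays in }\mathbb B(x,r)\big)\ge\mathrm{Cst}(\Delta,\alpha)\,\mathbb E[1/M_x].$$

At most $C$ of these events occur simultaneously, so $\sum_x1/M_x<\infty$ a.s. In particular, only $O(\sqrt n)$ vertices $x$ have $M_x\le\sqrt n$.

Suppose that $R$ is infinite and that $T$ is large. Then at least half of the vertices of $B_T$ are within distance $r+2$ of a vertex $v$ with $\hat Z_v(T)>\sqrt{n_T}$. There are thus at least $cn_T$ such vertices $v$. They lie in $B_T$ and satisfy $\zeta_v(T)\ge n_T^{1/3}$ by Lemma 3.1. Therefore $\omega_T\ge c\ln(2+n_T)\to\infty$.

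Whether or not $R$ is finite, once $n_T\ge2$ every vertex of $B_T$ has a neighbor in $B_T$. The $i$th largest of the numbers $\ln\zeta_x(T)$, $x\in B_T$, is at most $H_T/i$. Hence

$$T\le\sum_{x\in B_T}h_x(T)\le H_T(1+\ln n_T)+n_Tb_T.$$

If $R$ is finite, this gives $\omega_T\to\infty$, and so again $\omega_T\ge c\ln(2+n_T)$ for large $T$.

In both cases we deduce $T\le3H_T\ln(2+n_T)$ for large $T$. This implies $T\le n_T\omega_T^3$ and, since $n_T\le H_T$, also $H_T\ge T^{2/3}$. Finally,

$$H_T\le\sum_{x\in B_T}\ln^+\zeta_x(T)\le\Delta T+n_T\ln b_T\le\Delta T+H_T/2.\qquad\square$$

We record that, for large $T$,

$$n_T\le T,\qquad b_T\le2K\ln T,\qquad b_T\le\omega_T^2,\qquad\ln T\le C\omega_T.\tag{4}$$

### 3.3. Proof of Lemma 2.4.

We omit $\Theta$ from the notation. Let $s_1:=e^{-\tau_1}$. For $s>s_1$ we have $\theta_x(s)\le T$, and we put

$$\hat\zeta_x(s):=\zeta_x(\theta_x(s)),\qquad\tilde\zeta_x(s):=W_x\exp\Big(\sum_{v\sim x}\ell_v(\theta_v(s))\Big).$$

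By (2), the quantity to be bounded is

$$\sum_{x\in\bar B_T}\int_{s_1}^1s^{-1/2}\,\big|\hat\zeta_x(s)\mathbb 1_{\{s<U_x(0)\}}-\tilde\zeta_x(s)\big|\,ds.$$

Since $\hat\zeta_x(s)=W_x$ for $s\ge U_x(0)$, removing the indicator changes it by at most $2\sum_{x\in\bar B_T}W_x$. We show that the positive and negative parts of $\hat\zeta_x-\tilde\zeta_x$ each contribute at most $2D(T)$.

Let $t=\theta_x(s)$. The positive part vanishes unless $s<U_x(0)$, in which case $s=U_x(t)$. For $v\sim x$,

$$\ell_v(t)-\ell_v(\theta_v(s))\le\int_0^t\mathbb 1_{\{U_v\le s\}}\,d\ell_v\le\zeta_v(t)\,(s-U_v(t))^+.$$

Using $1-e^{-u}\le u$, we obtain

$$s^{-1/2}\big(\hat\zeta_x(s)-\tilde\zeta_x(s)\big)^+\le2\hat\zeta_x(s)\sum_{v\sim x}\zeta_v(t)\Big(\sqrt{U_x(t)}-\sqrt{U_v(t)}\Big)^+.$$

Under $s\mapsto t$, the measure $\hat\zeta_x(s)\,ds$ becomes $d\ell_x(t)$. Integrating and summing over $x$ gives at most $2D(T)$.

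For the negative part, let $I(t):=\int_{\theta_x(s)}^t\mathbb 1_{\{U_{Y_u}(u)>s\}}\,dh_x(u)$ for $t\ge\theta_x(s)$. Then $\tilde\zeta_x(s)\le\hat\zeta_x(s)e^{I(T)}$ and $\hat\zeta_x(s)e^{I(t)}\le\zeta_x(t)$. Hence

$$\tilde\zeta_x(s)-\hat\zeta_x(s)\le\int_{\theta_x(s)}^T\hat\zeta_x(s)e^{I}\,dI\le\int_0^T\mathbb 1_{\{U_x(t)\le s<U_{Y_t}(t)\}}\,\zeta_x(t)\,dh_x(t).$$

Integrate against $s^{-1/2}\,ds$ and sum over $x$. Since $dh_x=\mathbb 1_{\{x\sim Y_t\}}\,dt$, the result is again at most $2D(T)$. $\square$

### 3.4. Proof of Lemma 2.5.

Fix $T$ and write $U=U^T$. For an edge $e=\{x,v\}$, let $\gamma_e:=\zeta_x\zeta_v$, and put

$$I:=\sum_{e=\{x,v\}}\int_0^T\big(\sqrt{U_x}-\sqrt{U_v}\big)^2\,d\gamma_e.$$

We have $d\gamma_e\ge\gamma_e(d\ell_x+d\ell_v)$, and $2\zeta_vu\le\gamma_eu^2+\zeta_v/\zeta_x$ for all real $u$. Therefore

$$2D^T(T)\le I+\int_0^TN_{Y_t}(t)/\zeta_{Y_t}(t)\,dt.$$

By Lemma 3.2, it suffices to show that $I\le T\ln^2T$. The process $U$ is not adapted, but it becomes so once its initial value is prescribed. We integrate over all possible initial values.

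Let $B\ni v_0$ be finite and connected, and let $u\in(0,\infty)^B$. Put $f_x(t):=(u_x-\int_0^td\ell_x/\zeta_x)^{1/2}$ for $x\in B$, and $f_x:=0$ otherwise. On the event that $B_T\subset B$ and $U_x(0)<u_x$ for all $x\in B$, let

$$M^{B,u}:=\prod_{\text{jumps }t\le T}\frac{f_{Y_t}(t)}{f_{Y_{t-}}(t)}\ \exp\Big(-\int_0^T\sum_{v\sim Y_t}\zeta_v\Big(\frac{f_v}{f_{Y_t}}-1\Big)dt\Big).$$

Let $M^{B,u}:=0$ off this event. On the event, $M^{B,u}$ is the likelihood ratio of the process with jump rates $\zeta_vf_v/f_{Y_t}$. Hence $\mathbb E[M^{B,u}]\le1$. By Lemma A.2(iv), the variable

$$\mathcal M_T:=\sum_B(6\Delta)^{-|B|}\int_{(0,\infty)^B}M^{B,u}\prod_{x\in B}\frac{du_x}{(1+u_x)^2}$$

has mean at most 1. We set $\mathcal S_T:=\{\mathcal M_T>e^T\}$.

Each $f_x$ is nonincreasing, so the product over jumps is at least $f_{Y_T}(T)/f_{v_0}(0)$. Let $g_e:=(f_x-f_v)^2$ for $e=\{x,v\}$. While $Y$ is at $x$, we have $\gamma_e\dot g_e=\zeta_v(f_v/f_x-1)$. Integrating by parts, the exponent in $M^{B,u}$ is

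$$-\sum_e\int_0^T\gamma_e\,dg_e\ \ge\ \sum_e\int_0^Tg_e\,d\gamma_e-\sum_e\gamma_e(T)g_e(T).$$

In $\mathcal M_T$, keep only $B=B_T$ and $u_x=U_x(0)+\varepsilon_x$, where

$$\varepsilon_x\in[\eta_x/2,\eta_x],\qquad\eta_x:=\big(1+\zeta_x(T)N_x(T)\big)^{-1}.$$

Put $\varepsilon_x=0$ off $B_T$, so that $f_x^2=U_x+\varepsilon_x$ for all $x$. Then

$$g_e(T)\le\varepsilon_x+\varepsilon_v,\qquad\big(\sqrt{U_x}-\sqrt{U_v}\big)^2\le2g_e+2(\varepsilon_x+\varepsilon_v),\qquad\sum_e\gamma_e(T)(\varepsilon_x+\varepsilon_v)\le n_T.$$

The exponent is thus at least $I/2-2n_T$, and

$$\ln\mathcal M_T\ge\frac I2-Cn_T-2\sum_{x\in B_T}\ln\frac1{\eta_x}-3\sum_{x\in B_T}\ln\big(2+U_x(0)\big).$$

By Lemma 3.1(i) and $\sum_xh_x(T)\le\Delta T$, the first sum is at most $C(T+n_Tb_T)$, and $U_x(0)\le Te^{b_T}$. Off $\mathcal S_T$, (4) now gives $I=O(T\ln T)$. $\square$

## 4. Contraction of volume.

### 4.1. Statement of the result.

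In this section, $B$ is a finite graph with $n$ vertices and degrees at most $\Delta$, and $A$ is its adjacency matrix. Sums over $\{x,v\}$ run over its edges.

Let $w\in\mathbb R^B$, $L\ge1$ and $\Gamma\ge0$, and let $C_1$ be a constant to be chosen. Given an absolutely continuous path $y:[0,\infty)\to\mathbb R^B$ with a finite limit $y(\infty)$, put

$$z(\tau):=w+Ay(\tau)-\tau,\qquad r(\tau):=\dot y(\tau)-e^{z(\tau)}.$$

We call $y$ *$(w,L,\Gamma)$-admissible* if it satisfies the following three assumptions.

ASSUMPTION (H1). $0\le\dot y_x\le\kappa$ a.e., for all $x\in B$.

ASSUMPTION (H2). $\int_0^\infty(1+\tau)\|r(\tau)\|_1\,d\tau\le ne^{-2C_1L}$.

ASSUMPTION (H3). $\int_0^L\sum_{\{x,v\}}\dot y_x\wedge\dot y_v\,d\tau\ge\Gamma$.

PROPOSITION 4.1. *There is $C_1$, depending only on $\Delta$, with the following property. Let $\mathcal I$ and $\mathcal I'$ be translates of $[0,1]^B$. The endpoints $y(\infty)$ of the $(w,L,\Gamma)$-admissible paths with $y(0)\in\mathcal I$ and $y(\infty)\in\mathcal I'$ lie in a Borel set of measure at most $C^ne^{-\Gamma/\Delta}$.*

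Equation (3) expands some directions and contracts others. We separate them by means of the indefinite form $Q(u):=\langle u,Au\rangle$, which is nondecreasing along differences of solutions.

### 4.2. Notation and a linear estimate.

Let $E_+$ and $E_-$ be the spans of the eigenvectors of $A$ with positive and negative eigenvalues, and let $d_+$ and $d_-$ be their dimensions. Put $E:=E_+\oplus E_-$ and $d:=d_++d_-$. Let $\xi(u):=|A|^{1/2}u\in E$, with components $\xi^\pm(u)\in E_\pm$. Then

$$Q(u)=\|\xi^+(u)\|_2^2-\|\xi^-(u)\|_2^2.$$

We also use the truncated exponential $\phi(z):=\int_{-\infty}^z(e^u\wedge\kappa)\,du$. Both $\phi$ and $\phi'$ are $\kappa$-Lipschitz, and they lie between $e^z\wedge\kappa$ and $e^z$. Under (H1), it follows that

$$|\dot y_x-\phi(z_x)|\le|r_x|,\qquad|\dot y_x-\phi'(z_x)|\le|r_x|.\tag{5}$$

LEMMA 4.1. *Let $m:[0,L]\to[0,\kappa]^B$ be continuous, and let $J_\tau$ solve $\dot J=\mathrm{diag}(m)AJ$ with $J_0=\mathrm{Id}$. There are orthonormal vectors $e_i\in E$ and numbers $\mu_i\ge e^{-2\kappa\Delta L}$, $1\le i\le d_-$, such that*

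$$Q(J_Lu)\ge-\sum_i\mu_i\langle\xi(u),e_i\rangle^2\quad\text{for all }u\in\mathbb R^B$$

*and*

$$\prod_i\sqrt{\mu_i}\le\exp\Big(-\frac1\Delta\int_0^L\sum_{\{x,v\}}m_x\wedge m_v\,d\tau\Big).$$

PROOF. Let $\Sigma$ be the operator equal to $\pm\mathrm{Id}$ on $E_\pm$. Then $\xi(J_\tau u)=\hat J_\tau\xi(u)$, where $\hat J$ is the flow on $E$ generated by $|A|^{1/2}\mathrm{diag}(m)|A|^{1/2}\Sigma$. This generator has norm at most $\kappa\Delta$. With $S_\tau:=\hat J_\tau^*\Sigma\hat J_\tau$, we have

$$Q(J_\tau u)=\langle\xi(u),S_\tau\xi(u)\rangle,\qquad\|S_\tau^{-1}\|\le e^{2\kappa\Delta\tau}.$$

The operator $S_\tau$ has exactly $d_-$ negative eigenvalues $-\mu_i(\tau)$, with orthonormal eigenvectors $e_i(\tau)$. Their values at $\tau=L$ satisfy all the claims, except possibly the bound on the product.

Fix $\tau$, choose $u_i$ with $\xi(u_i)=e_i/\sqrt{\mu_i}$, and let $g_i:=J_\tau u_i$. Then $\langle g_i,Ag_j\rangle=-\mathbb 1_{\{i=j\}}$. Since $S_\tau$ is $C^1$ and invertible, $\sum_i\ln\mu_i$ is $C^1$. Using $\frac d{d\tau}Q(J_\tau u)=2\sum_xm_x(AJ_\tau u)_x^2$, we get

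$$\frac d{d\tau}\sum_i\ln\mu_i=-\sum_i\frac{\langle e_i,\dot S_\tau e_i\rangle}{\mu_i}=-2\sum_xm_xp_x,\qquad p_x:=\sum_i(Ag_i)_x^2.$$

Let $\{x,v\}$ be an edge and let $u:=\mathbb 1_x-\mathbb 1_v$, so that $Q(u)=-2$. The vector $u':=u+\sum_i\langle u,Ag_i\rangle g_i$ is $Q$-orthogonal to every $g_i$. Hence $Q(u')\ge0$, for otherwise $Q$ would be negative definite on a space of dimension $d_-+1$. This reads

$$2\le\sum_i\big((Ag_i)_x-(Ag_i)_v\big)^2\le2(p_x+p_v).$$

Therefore

$$\Delta\sum_xm_xp_x\ge\sum_{\{x,v\}}(m_xp_x+m_vp_v)\ge\sum_{\{x,v\}}m_x\wedge m_v.$$

We integrate over $[0,L]$, using $\mu_i(0)=1$. $\square$

### 4.3. Proof of Proposition 4.1.

Let $\varepsilon:=e^{-C_1L}$ and $\eta:=\varepsilon^{9/8}$. The constants $C$ below do not depend on $C_1$. We choose $C_1$ so large that each factor $e^{CL}$ that appears is at most $\varepsilon^{-1/8}$. We divide the paths under consideration into finer and finer classes, using Lemma A.2(i).

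*Step 1: monotonicity.* Let $y$ and $y'$ be two of the paths, and let $\delta:=y'-y$. By (H1), $z'-z=A\delta$ has sup norm at most $C(1+\tau)$. Moreover,

$$\frac d{d\tau}Q(\delta)=2\langle z'-z,e^{z'}-e^z\rangle+2\langle A\delta,r'-r\rangle,$$

and the first term is nonnegative. By (H2),

$$Q(\delta(\infty))\ge Q(\delta(\tau))-C\varepsilon^2n\qquad\text{for all }\tau\ge0.\tag{6}$$

*Step 2: coarse classes.* The vectors $\xi^-(y(0))$ and $\xi^+(y(\infty))$ range over balls of radius $\sqrt{\Delta n}$. Divide the paths into at most $(C/\varepsilon)^d$ *coarse classes*, in each of which both vectors vary by at most $2\varepsilon\sqrt n$. For two paths in the same class, (6) gives

$$\|\xi^+(\delta(0))\|_2^2\le Q(\delta(0))+4\varepsilon^2n\le Q(\delta(\infty))+C\varepsilon^2n\le C\varepsilon^2n.$$

Hence

$$\|\xi(\delta(0))\|_2\le C\varepsilon\sqrt n.\tag{7}$$

From now on we fix a coarse class and a path $\bar y$ in it. We apply Lemma 4.1 with $m:=\phi'(\bar z)$. By (5), (H2) and (H3),

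$$\prod_i\sqrt{\mu_i}\le e^{n-\Gamma/\Delta}.\tag{8}$$

*Step 3: linearization on $[0,L]$.* Let $y$ belong to the class, and let $\delta:=y-\bar y$. By (5),

$$\dot\delta=\phi(\bar z+A\delta)-\phi(\bar z)+\tilde r,\qquad\int_0^\infty(1+\tau)\|\tilde r\|_1\,d\tau\le2\varepsilon^2n.$$

Thus $\frac d{d\tau}\|A\delta\|_2^2\le C\|A\delta\|_2^2+C(1+\tau)\|\tilde r\|_1$. By (7) and Gronwall's lemma,

$$\|A\delta(\tau)\|_2\le e^{CL}\varepsilon\sqrt n\le\varepsilon^{7/8}\sqrt n,\qquad0\le\tau\le L.\tag{9}$$

Next, $\|\dot\delta-\mathrm{diag}(m)A\delta\|_1\le\kappa\|A\delta\|_2^2+\|\tilde r\|_1$. By Gronwall's lemma again, $\rho_y:=\delta(L)-J_L\delta(0)$ satisfies

$$\|\rho_y\|_1\le e^{CL}\varepsilon^{7/4}n\le\varepsilon^{3/2}n.$$

Divide the class according to the integer vector $\lfloor\varepsilon^{-3/2}\rho_y\rfloor$. This vector has $\ell^1$ norm at most $2n$, so there are at most $C^n$ subclasses by Lemma A.2(iii).

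Now let $\delta=y'-y$ be the difference of two paths in the same subclass. Then $\|\delta(L)-J_L\delta(0)\|_2\le\varepsilon^{3/2}\sqrt n$, and $\|A\delta(L)\|_2\le2\varepsilon^{7/8}\sqrt n$ by (9). It follows that

$$|Q(\delta(L))-Q(J_L\delta(0))|\le C\varepsilon^{19/8}n\le C\eta^2n.\tag{10}$$

*Step 4: monotonicity at the finer scale.* We need (6) with $\eta^2$ in place of $\varepsilon^2$. Steps 1–3 use (H2) only through the bound $\int_0^\infty(1+\tau)\|r\|_1\,d\tau\le\varepsilon^2n$, and they require only that $\varepsilon\le e^{-CL}$ for a large enough $C$. We may therefore double $C_1$ while keeping $\varepsilon$ and $\eta$ unchanged. With this final choice of $C_1$, the right-hand side of (H2) is $\varepsilon^4n$, and Step 1 gives

$$Q(\delta(\infty))\ge Q(\delta(L))-C\eta^2n.\tag{11}$$

*Step 5: fine classes.* By (7), the vector $\big(\sqrt{\mu_i}\,\langle\xi(y(0)-\bar y(0)),e_i\rangle\big)_{i\le d_-}$ lies in an ellipsoid with semi-axes $C\varepsilon\sqrt{\mu_in}\ge\eta\sqrt n$. The vector $\xi^+(y(\infty))$ lies in a ball of radius $2\varepsilon\sqrt n$. Divide each subclass into at most

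$$(C\varepsilon/\eta)^d\prod_i\sqrt{\mu_i}$$

*fine classes*, in each of which both vectors vary by at most $2\eta\sqrt n$.

For two paths in the same fine class, Lemma 4.1 gives $Q(J_L\delta(0))\ge-4\eta^2n$. By (10) and (11), $Q(\delta(\infty))\ge-C\eta^2n$. Since $\|\xi^+(\delta(\infty))\|_2\le2\eta\sqrt n$, we conclude that

$$\|\xi(\delta(\infty))\|_2\le C\eta\sqrt n.$$

*Step 6: volumes.* In a fine class, $\xi(y(\infty))$ thus lies in a ball of $E$ of radius $C\eta\sqrt n$. The projection of $y(\infty)$ on $\ker A$ lies in a ball of radius $\sqrt n$. Up to sign, the product of the nonzero eigenvalues of $A$ is a coefficient of its characteristic polynomial, hence a nonzero integer. So $|A|^{1/2}$ has determinant at least 1 on $E$.

By Lemma A.2(ii), the endpoints of a fine class lie in a closed set of measure at most $C^n\eta^d$. Summing over all classes and using (8), we obtain the bound

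$$(C/\varepsilon)^d\cdot C^n\cdot(C\varepsilon/\eta)^d\,e^{n-\Gamma/\Delta}\cdot C^n\eta^d\le C^ne^{-\Gamma/\Delta}.\qquad\square$$

## 5. Proofs of Propositions 2.1 and 2.2.

### 5.1. Proof of Proposition 2.1.

**5.1.1.** *A preliminary result.* We first check that the walk produces an admissible path.

LEMMA 5.1. *There is $c_1>0$, depending only on $\Delta$, such that the following holds almost surely for large $T$. There are integers $k,L\in[1,2\Delta H_T]$ for which $y^T(k+\cdot)$ is $(\ln W-k,L,c_1H_T)$-admissible on the graph induced by $B_T$.*

PROOF. We omit $T$ from $B_T$, $n_T$, $H_T$, $\omega_T$ and $y^T$. On $B$, put $z:=\ln W+Ay-\tau$ and $r:=\dot y-e^z$. Lemmas 2.3 and 2.4 and (4) show that

$$\int_0^\infty e^{\tau/2}\|r\|_1\,d\tau\le n\omega^6\tag{12}$$

whenever $T$ is large and $D^T(T)\le T\ln^2T$.

This condition in fact holds for *all* large $T$. Indeed, each $M^{B,u}$ in Section 3.4, viewed as a function of $T$, is a nonnegative supermartingale with right-continuous paths. Hence $(\mathcal M_T)$ is a nonnegative supermartingale, and it is a.s. bounded over rational $T$. By Fatou's lemma it is then bounded over all $T$. So $\mathcal S_T$ fails for large $T$, and Lemma 2.5 applies.

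Let $k_*$ attain the supremum that defines $H$. Then $\omega\le k_*\le H$, and $H/k_*$ vertices of $B$ satisfy $\ln\zeta_x(T)\ge k_*$. Put

$$k_1:=\lceil k_*/4\rceil,\qquad L:=\lfloor k_*/(32C_1)\rfloor,\qquad\tau_2:=2\Delta k_*.$$

For every $k\ge k_1$, the path $y(k+\cdot)$ satisfies (H1), by Corollary 3.1(ii) and (4). It also satisfies (H2), since by (12)

$$\int_k^\infty(1+\tau-k)\|r\|_1\,d\tau\le2e^{-k_*/8}nk_*^6\le ne^{-k_*/16}.$$

In particular, there is $\tau_1\in[k_1,k_1+1]$ with $\sum_xe^{z_x(\tau_1)}\le(\kappa+1)n$. Note that $\tau_1\le k_*/2$. It remains to choose $k$ so that (H3) holds.

At most $H/\tau_2$ vertices $v\in B$ have $\ln\zeta_v(T)\ge\tau_2$. Hence at least $H/(2k_*)$ vertices $x\in B$ have $\ln\zeta_x(T)\ge k_*$ and no such neighbor. For these $x$, (2) gives $\dot y_v\le e^{\tau_2-\tau}$, and so $y_v(\infty)-y_v(\tau_2)\le1$, for all $v\sim x$. Therefore

$$\big(Ay(\tau_2)-Ay(\tau_1)\big)_x\ge\ln\zeta_x(T)-\Delta-\tau_1-z_x(\tau_1)\ge k_*/2-\Delta-e^{z_x(\tau_1)}.$$

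Summing over these vertices,

$$\Delta\int_{\tau_1}^{\tau_2}\|\dot y\|_1\,d\tau\ge H/4-Cn.\tag{13}$$

On the other hand, by (5),

$$\frac d{d\tau}\sum_x\phi(z_x)=\sum_x\phi'(z_x)\big((A\dot y)_x-1\big)\le\langle\dot y,A\dot y\rangle-\|\dot y\|_1+C\|r\|_1.$$

Integrate this over $[\tau_1,\tau_2]$, and use $0\le\phi(z)\le e^z$ and $\dot y_x\dot y_v\le\kappa(\dot y_x\wedge\dot y_v)$. With (13), we get

$$2\kappa\int_{\tau_1}^{\tau_2}\sum_{\{x,v\}}\dot y_x\wedge\dot y_v\,d\tau\ge\frac H{4\Delta}-Cn\ge\frac H{8\Delta},$$

since $H/n\to\infty$. The interval $[\tau_1,\tau_2]$ is covered by at most $C$ intervals $[k,k+L]$ with integer $k\in[k_1,\tau_2]$. One of them gives (H3) with $\Gamma=c_1H$. $\square$

**5.1.2.** *Application of Proposition 4.1.* Let $c_0:=c_1/(6\Delta)$, and let $\omega_0=\mathrm{Cst}(\Delta,\alpha)$ be large. For fixed $T\ge1$, let $\mathcal E_T$ be the event that the conclusion of Lemma 5.1 holds and that

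$$\omega_T\ge\omega_0,\qquad T\le n_T\omega_T^3,\qquad H_T\ge T^{2/3},\qquad\ln\zeta_{Y_T}(T)<c_0H_T.$$

We split $\mathcal E_T$ according to the values of $B_T=B$, $\lceil H_T\rceil=j$, $k$ and $L$. With $n=|B|$, these satisfy

$$j\ge T^{2/3},\qquad j/n\ge\omega_0,\qquad T\le n(j/n)^3,\qquad k,L\le2\Delta j.$$

For such values, consider the event

$$\mathcal E:=\big\{B_T=B,\ \ \zeta_{Y_T}(T)\le e^{c_0j},\ \ y^T(k+\cdot)\text{ is }(\ln\zeta(0)-k,L,c_1j/2)\text{-admissible}\big\},$$

which is defined in terms of the initial weights $\zeta(0)$ and the trajectory.

If $W_x$ has the Gamma law of shape $\beta$ and $u\ge0$, the density of $W_x$ is at most $e^{\beta u}$ times that of $W_xe^u$. Hence, for every $\lambda\in[0,1]^B$,

$$\mathbb P(\mathcal E)\le e^{(\alpha+1)\Delta n}\,\mathbb E\big[P_{We^{A\lambda}}(\mathcal E)\big].\tag{14}$$

Fix $W$. If $\zeta(0)=We^{A\lambda}$ and $\mathcal E$ occurs, then $\lambda+y^T(k+\cdot)$ is $(\ln W-k,L,c_1j/2)$-admissible. This path ends at $\lambda+\ell(T)$, and both of its endpoints are nonnegative with $\ell^1$ norm at most $T+n$. By Lemma A.2(iii), at most $C^n(j/n)^{6n}$ pairs of unit cubes are needed to cover the possible pairs of endpoints.

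By Proposition 4.1, $\lambda+\ell(T)$ therefore lies in a Borel set $\mathcal X$ that does not depend on $\lambda$ and satisfies

$$\mathrm{Leb}(\mathcal X)\le C^n(j/n)^{6n}e^{-3c_0j}.$$

Average (14) over $\lambda$, apply Lemma 2.2 with $M=e^{c_0j}$, and use $\mathbb E[1/W_{v_0}]\le\alpha$. This gives

$$\mathbb P(\mathcal E)\le\big(\mathrm{Cst}(\Delta,\alpha)\,(j/n)^6\big)^n\,e^{-2c_0j}.$$

There are at most $(3\Delta)^n$ sets $B$ of size $n$. If $\omega_0$ is large enough, the sum over these sets is at most $e^{-c_0j}$. Summing over $n$, $k$, $L$ and $j$,

$$\mathbb P(\mathcal E_T)\le\sum_{j\ge T^{2/3}}4\Delta^2j^3e^{-c_0j}.$$

Thus $\int_1^\infty e^{\sqrt T}\,\mathbb P(\mathcal E_T\cup\mathcal S_T)\,dT<\infty$. By Lemmas 2.3, 2.5 and 5.1, almost surely $\mathcal E_T\cup\mathcal S_T$ occurs for every large $T\in\mathcal T$. Fubini's theorem completes the proof. $\square$

### 5.2. Proof of Proposition 2.2.

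The argument is pathwise. We use the infinite horizon, write $U=U^\infty$ and $y=y^\infty$, and put

$$q(\tau):=e^{-\tau}W\big(e^{Ay(\tau)}-1\big).$$

**5.2.1.** *An equation for $q$.* Let $t$ be large. If $t\notin\mathcal T$, then $1/\zeta_{Y_t}(t)\le\exp(-c_0t^{2/3})$. In any case $1/\zeta_{Y_t}(t)\le e^{b_t}\le t^{2K}$. Proposition 2.1 therefore gives, for large $T$,

$$\sum_xU_x(T)=\int_T^\infty\frac{dt}{\zeta_{Y_t}(t)}\le e^{-\sqrt T/2}.\tag{15}$$

Choose $T'\in[T^3,T^3+1]\setminus\mathcal T$. On $[0,T]$ we have $0\le U_x-U_x^{T'}\le e^{-\sqrt{T'}/2}$, and the weights on $\bar B_T$ are at most $b_Te^T$. Hence

$$D^\infty(T)\le D^{T'}(T')+\Delta Tb_Te^Te^{-\sqrt{T'}/4}\le T^4.$$

Let $\tau$ be large and put $T(\tau):=4\tau^2$. By (15), $U_x(T(\tau))\le e^{-\tau}$ for all $x$. Up to time $\tau$, the path $y$ is thus supported in $B_{T(\tau)}$, and $q$ is supported in $\bar B_{T(\tau)}$. By (4), the latter set has $O(\tau^2)$ elements, on which $W_x=O(\ln\tau)$. Lemma 2.4 gives $\int_0^\tau e^{\sigma/2}\|\dot y-q\|_1\,d\sigma=O(\tau^8)$, and so

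$$\int_0^\infty e^{\tau/4}\|\dot y-q\|_1\,d\tau<\infty.\tag{16}$$

By Corollary 3.1(ii), $\|\dot y\|_\infty\le\kappa$ for large $\tau$. Since $e^\tau q_x(\tau)$ is nondecreasing, (16) yields, for large $\tau$ and all $x$,

$$q_x(\tau)\le e\int_\tau^{\tau+1}q_x\le3\kappa.$$

Finally, $\dot q=-q+(q+e^{-\tau}W)A\dot y$. The bounds above allow us to write this as

$$\dot q=q\,(Aq-1)+\rho,\qquad\int^\infty e^{\tau/4}\|\rho\|_1\,d\tau<\infty.\tag{17}$$

**5.2.2.** *Reduction to a bounded number of vertices.* We claim that, for large $\tau$,

$$\big|\{x:q_x(\tau)>2e^{-\tau/2}\}\big|\le4/c_0.\tag{18}$$

Let $t_\tau:=\inf\{t:c_0H_t\ge2\tau\}$. This time is finite and tends to infinity with $\tau$. If $t>t_\tau$ and $t\notin\mathcal T$, then $\zeta_{Y_t}(t)\ge e^{c_0H_t}\ge\max(e^{2\tau},18\Delta b_t)$. By Corollary 3.1(i), $U_{Y_t}(t)\le e^{-\tau}$, so these times do not contribute to $y(\tau)$. The remaining times after $t_\tau$ have total length at most $\ln2$. Hence

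$$q_x(\tau)\le2e^{-\tau}\zeta_x(t_\tau)\qquad\text{for all }x.$$

The vertices counted in (18) thus belong to $\bar B_{T(\tau)}$ and satisfy $\zeta_x(t_\tau)>e^{\tau/2}$. By continuity, they all satisfy $\zeta_x(t)>e^{\tau/2}$ at some common time $t<t_\tau$. They belong to $B_t$, since otherwise Lemma 3.1 would give $\zeta_x(t)\le4\alpha+b_{T(\tau)}$. Their number is therefore at most $2H_t/\tau\le4/c_0$, as claimed.

**5.2.3.** *Convergence.* For finitely supported $q\ge0$, let

$$F(q):=\tfrac12\langle q,Aq\rangle-\sum_xq_x,\qquad\Psi(q):=\sum_xq_x\big((Aq)_x-1\big)^2.$$

On a finite graph, the polynomial $P(u):=F(u^2)$ satisfies $\|\nabla P(u)\|_2^2=4\Psi(u^2)$. Apply Theorem A.1 at each point of the cube $0\le u\le\sqrt{3\kappa}$, and extract a finite subcover. Do this for each of the finitely many graphs with at most $4/c_0$ vertices. We obtain a finite set $\mathcal C\subset\mathbb R$ and $\beta\in(1,2)$ such that

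$$\mathrm{dist}(F(q),\mathcal C)^\beta\le C\,\Psi(q)$$

whenever $0\le q\le3\kappa$ and $q$ has at most $4/c_0$ nonzero coordinates.

By (18), $q(\tau)$ is within $O(\tau^2e^{-\tau/2})$ of such a vector in $\ell^1$. Hence, for large $\tau$, $\|q(\tau)\|_1\le C$ and

$$\mathrm{dist}(F(q(\tau)),\mathcal C)^\beta\le C\big(\Psi(q(\tau))+e^{-\tau/4}\big).\tag{19}$$

By (17), $\frac d{d\tau}F(q)=\Psi(q)+O(\|\rho\|_1)$. Since $F(q)$ is bounded, the function

$$g(\tau):=\int_\tau^\infty\big(\Psi(q(\sigma))+e^{-\sigma/4}\big)\,d\sigma$$

is finite, and $F(q(\tau))$ has a limit $F_\infty$, with

$$g(\tau)=F_\infty-F(q(\tau))+O(e^{-\tau/4}).$$

As $\liminf\Psi(q(\tau))=0$, (19) shows that $F_\infty\in\mathcal C$. For large $\tau$, the distance in (19) is then $|F(q(\tau))-F_\infty|$, and (19) gives $g^\beta=O(-\dot g)$. Consequently

$$\sqrt{\Psi(q)}\le\sqrt{-\dot g}=O\big(-\dot g\,g^{-\beta/2}\big),$$

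which is integrable because $\beta<2$. By (17) and the Cauchy–Schwarz inequality, $\|\dot q\|_1\le C\sqrt{\Psi(q)}+\|\rho\|_1$. Thus $q(\tau)$ converges in $\ell^1(V)$ to a vector $q^*$ with $\|q^*\|_1\le C$.

Let $S:=\{x:(Aq^*)_x\ge1/2\}$. Then $|S|\le2\Delta\|q^*\|_1\le C$. For large $\tau$, we have $(Aq(\tau))_x\le3/4$ for all $x\notin S$, so

$$\frac d{d\tau}\sum_{x\notin S}q_x\le-\frac14\sum_{x\notin S}q_x+\|\rho\|_1.$$

It follows that $\sum_{x\notin S}q_x$ is integrable. By (16), so is $\sum_{x\notin S}\dot y_x$. Since $y(0)$ is finitely supported, we conclude that

$$\sum_{x\notin S}\ell_x(\infty)=\sum_{x\notin S}y_x(\infty)<\infty.\qquad\square$$

## APPENDIX: GENERAL RESULTS

LEMMA A.1. *Let $\Pi$ be a counting process with continuous compensator $\Lambda$, both starting from 0. For all $p>0$,*

$$\mathbb P\Big(\sup_t(\Pi_t-2\Lambda_t)>p\Big)\le e^{-p},\qquad\mathbb P\Big(\sup_t(\Lambda_t/2-\Pi_t)>p\Big)\le e^{-p}.$$

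PROOF. Apply the maximal inequality to the nonnegative supermartingales $\exp(\theta\Pi_t-(e^\theta-1)\Lambda_t)$, with $\theta=\pm1$. $\square$

LEMMA A.2. (i) *An ellipsoid with semi-axes $\sigma_i\ge\sigma$ can be divided into at most $\prod_i(4\sigma_i/\sigma)$ sets of diameter at most $2\sigma$.*

(ii) *For $d\le n$, a ball of radius $\sqrt n$ in $\mathbb R^d$ has volume at most $(e\sqrt\pi)^n$.*

(iii) *At most $(e(1+M/n))^n$ points of $\mathbb N^n$ have $\ell^1$ norm at most $M$.*

(iv) *At most $(3\Delta)^n$ connected sets of $n$ vertices of $G$ contain $v_0$.*

PROOF. For (i), take a maximal $\sigma$-separated subset. The open balls of radius $\sigma/2$ around its points are disjoint and lie in the ellipsoid dilated by 2. For (ii), bound the indicator of the ball by $e^{n-\|u\|_2^2}$. For (iii), the number is $\binom{\lfloor M\rfloor+n}{n}$. Statement (iv) follows from the standard bound $(e\Delta)^n$ on the number of connected sets. $\square$

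THEOREM A.1 (Łojasiewicz [6]). *Let $P$ be real analytic near $u_0\in\mathbb R^m$. There are $\beta\in(1,2)$ and $M<\infty$ such that $|P(u)-P(u_0)|^\beta\le M\|\nabla P(u)\|_2^2$ for all $u$ in a neighborhood of $u_0$.*
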